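\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\id}{\mathrm{id}}

\begin{document}
\title[Smooth taut foliations and left orders]{Smooth taut foliations and left orders in Dehn fillings of surface bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a surface bundle whose fiber has positive genus and any number of boundary components. We show that every real multislope near that of the fiber is realized by a $C^\infty$ taut foliation that is linear on the boundary. For pseudo-Anosov monodromy we also give explicit conditions under which a filling has an $\R$-covered taut foliation or a left-orderable fundamental group. For every hyperbolic fibered knot in an integer homology sphere, these conditions hold for all nonzero slopes near $0$. For such a knot in $S^3$, of genus $g$ and with finite degeneracy slope greater than $2g$, they give left-orderability for all slopes less than $2g-1$.
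\end{abstract}

\maketitle

\section{Introduction}

An open book decomposition presents a closed orientable 3-manifold as a Dehn filling of a surface bundle
$$M=F\times[0,1]/(x,1)\sim(h(x),0),$$
where $F$ is a compact oriented surface and $h$ preserves the orientation and each boundary component. Filling along the boundary of the fiber gives a closed surface bundle. This paper concerns the structure that survives in nearby fillings.

Kalelkar and Roberts \cite{KR}, extending work of Roberts \cite{Ro} on connected boundary, proved that if $F$ has positive genus then all rational multislopes near that of the fiber are realized by transversely oriented taut foliations. Massoni \cite{Ma} has since extended this to large surgeries on links transverse to any aspherical taut foliation. Massoni and Zung \cite{MZ} have described the structure of the set of real multislopes realized by foliations transverse to a fixed flow. These constructions use branched surfaces or pairs of contact structures. They give only $C^0$ foliations, and they do not control the leaf space. We strengthen the theorem of Kalelkar and Roberts in both respects. Terminology is fixed in Section~\ref{prelims}.

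\begin{theorem}\label{Main}
Suppose $F$ has positive genus. For any monodromy, every real multislope in a neighborhood of the multislope of the fiber is realized by a transversely oriented $C^\infty$ taut foliation of $M$ that is linear on $\partial M$.
\end{theorem}

Capping off the boundary leaves with disks gives the closed version.

\begin{corollary}\label{Maincor}
Every Dehn filling of $M$ along a rational multislope in this neighborhood has a transversely oriented $C^\infty$ taut foliation transverse to the cores of the filling tori.
\end{corollary}

Examples of Baldwin and Etnyre \cite{BE} indicate that no neighborhood works for all monodromies; see \cite[Section 4]{KR}. Our second theorem gives explicit regions under a cohomological hypothesis.

Let the monodromy be pseudo-Anosov. Remove the singular orbits of its suspension flow from $M$ to get a compact manifold $M^\circ$ with boundary tori $T_1,\dots,T_l$. Let $\delta_i\in H_1(T_i)$ be the degeneracy locus, and let $w\in H^1(M^\circ;\Z/2)$ be the obstruction to co-orienting the stable foliation. Call an integral class \emph{positive} if it is represented by a map $M^\circ\to\R/\Z$ that strictly increases along the flow.

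\begin{theorem}\label{Order}
Let $Y$ be the filling of $M^\circ$ along slopes $\alpha_i$ with $n_i=|\alpha_i\cdot\delta_i|\ge3$. Suppose that $u\in H^1(M^\circ;\Z)$ reduces to $w$ modulo $2$ and that
$$|u(\alpha_i)|<n_i\qquad(1\le i\le l).$$
\begin{enumerate}
\item[(a)] If for each $i$ either $u(\delta_i)\ne0$ or $\frac12(n_i+u(\alpha_i))$ is prime to $n_i$, then $\pi_1(Y)$ is left-orderable.
\item[(b)] If $u$ is positive, then $Y$ has a transversely oriented $\R$-covered taut foliation transverse to the cores of the filling tori.
\end{enumerate}
\end{theorem}

For knots in homology spheres the hypothesis can always be met near the fiber slope.

\begin{corollary}\label{Near}
Let $L$ be a hyperbolic fibered link in an integer homology sphere, with fiber of positive genus.
\begin{enumerate}
\item[(a)] If $L$ is a knot, then every rational surgery sufficiently close to $0$ has a transversely oriented $\R$-covered taut foliation.
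\item[(b)] If $L$ is a knot, or more generally if its pairwise linking numbers vanish, then every rational surgery sufficiently close to the multislope of the fiber has left-orderable fundamental group.
\end{enumerate}
\end{corollary}

For a hyperbolic fibered knot in $S^3$, write the degeneracy locus as $P\mu+d\lambda$ with $P\ge1$. Then $|d|\le1$ by \cite{GO}, and after mirroring we may assume $d\ge0$.

\begin{corollary}\label{Sphere}
Let $K\subset S^3$ be a hyperbolic fibered knot of genus $g$. Surgery on $K$ with rational slope $r$ has left-orderable fundamental group in each of the following cases:
\begin{enumerate}
\item[(a)] $d=0$ and $|r|<\min(P,2g-1)$;
\item[(b)] $d=1$ and $r<P/2$;
\item[(c)] $d=1$, $P>2g$ and $r<2g-1$.
\end{enumerate}
\end{corollary}

If $K$ has a positive L-space surgery, the slopes $r<2g-1$ are exactly its non-L-space slopes \cite{OS}. For such knots (c) is therefore the full range predicted by the L-space conjecture \cite{BGW}.

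Intervals of left-orderable slopes about $0$ were known under hypotheses on the Alexander polynomial \cite{CuD,HZ}, and when the stable foliation of the monodromy is co-orientable. In the latter case Zung \cite{Zu} treats monodromies that preserve the co-orientation, with filling slopes of the same sign. Zhao \cite{Zh} treats those that reverse it, and obtains $\R$-covered foliations. His range of slopes is the one in Theorem~\ref{Order} with $u$ the class of the fiber, and he also allows $n_i=2$. When $w\ne0$, part (b) can be deduced from his theorem by refibering $M^\circ$, although our proof is independent. Part (a) needs no positivity, and this is what yields Corollary~\ref{Sphere}. In Section~\ref{Examples} it settles a case left open in \cite{Zh}.

The proof of Theorem~\ref{Main} replaces the oriented sequences of arcs of \cite{Ro,KR} by a path in cohomology. It then removes an error by commutators, a device familiar from the work of Mather and Thurston. The proof of Theorem~\ref{Order} reorders the branches of a leaf space at its vertices. That idea is the flipping of Calegari and Dunfield \cite{CD} and the recalibration of Boyer, Gordon and Hu \cite{BGH}, which produce actions on circles. We order infinitely many copies of each branch linearly instead, and the resulting order need not come from a circle. Dicks and \v{S}uni\'c \cite{DS} also assemble orders on trees from local orders.

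We do not claim that the foliations of Theorem~\ref{Order} are smooth, and we do not prove Corollary~\ref{Near} for arbitrary fibered links.

\section{Preliminaries}\label{prelims}

\subsection{Foliations and multislopes}
A foliation is \emph{taut} if some closed transversal meets every leaf. It is \emph{$\R$-covered} if its lift to the universal cover has leaf space $\R$. The foliations of Theorem~\ref{Order} are topological; their leaves can be smoothed by an isotopy \cite{Ca}.

Let $F$ have genus $g\ge1$ and oriented boundary circles $\lambda_1,\dots,\lambda_k$. After an isotopy, $h$ is a diffeomorphism equal to the identity near $\partial F$. Choose $x_i\in\lambda_i$, and let $\mu_i=\{x_i\}\times[0,1]$, a closed curve on the boundary torus $T_i$. A foliation \emph{realizes $s\in\R^k$ linearly} if its restriction to each $T_i$ is smoothly isotopic to the foliation by lines in the direction $\lambda_i+s_i\mu_i$. The fiber has multislope $0$.

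\subsection{Holonomy}
Let $\D$ be the group of increasing $C^\infty$ diffeomorphisms of $\R$. Put $\tau_s(t)=t+s$, and let $\D_\Z$ be the centralizer of $\tau_1$ in $\D$. Write $[b,a]=bab^{-1}a^{-1}$.

Let $\Pi$ be the fundamental groupoid of $F$ with base points $x_1,\dots,x_k$, with paths composed from right to left. It is freely generated by standard loops $a_j,b_j$ at $x_k$ together with, for $i<k$, the loop $\lambda_i$ and a path $p_i$ from $x_k$ to $x_i$. We choose these so that
\begin{equation}\label{relation}
\lambda_k=[b_1,a_1]\cdots[b_g,a_g]\prod_{i<k}p_i^{-1}\lambda_i^{-1}p_i .
\end{equation}
A \emph{representation} is a homomorphism $\rho:\Pi\to\D$. It may be prescribed arbitrarily on the generators.

\begin{lemma}\label{glue}
There is $\epsilon_0>0$ with the following property. Let $\rho$ be a representation under which each generator $\gamma$ moves all points by less than $\epsilon_0$ and satisfies
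\begin{equation}\label{match}
\rho(\gamma)(t+1)=\rho(h\gamma)(t)+1\qquad(|t|\le0.1).
\end{equation}
Then $M$ has a transversely oriented $C^\infty$ foliation, transverse to a suspension flow, all of whose leaves meet $\mu_k$. Its holonomy on $T_i$ along $\lambda_i$ is the element of $\D_\Z$ that agrees with $\rho(\lambda_i)$ on $[0,1]$.
\end{lemma}

\begin{proof}
View $F$ as $k$ disks, one at each base point, with a band for each generator. Foliate $F\times\R$ horizontally over the disks. Over the band of $\gamma$, use the straight-line isotopy from $\id$ to $\rho(\gamma)$, made stationary near its ends. This gives a smooth foliation transverse to the vertical lines, with holonomy $\rho$. Write $H_p$ for its holonomy along a path $p$. For $p$ in a fixed compact family, $H_p$ moves points by $O(\epsilon_0)$.

Cover $F$ by finitely many small disks and half-disks, and join each to $x_k$ by a path. This assigns to each $x\in F$ finitely many homotopy classes of paths $p$ from $x_k$ to $x$. Put
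$$\Psi(x,t)=\bigl(h(x),\,H_{hp}\,\tau_{-1}H_p^{-1}(t)\bigr).$$
Two choices of $p$ differ by one of finitely many elements of $\Pi$. If $\epsilon_0$ is small, \eqref{match} holds for these elements, and for $\lambda_k$, when $|t|\le0.05$. So $\Psi$ is well defined on $F\times[0.97,1.03]$. It is a smooth leaf-preserving embedding covering $h$, within $O(\epsilon_0)$ of the map $(x,t)\mapsto(h(x),t-1)$. Including the $p_i$ among the chosen paths shows that $\Psi(x_i,t)=(x_i,t-1)$.

Glue up the region between $\Psi(F\times\{1\})$ and $F\times\{1\}$ by $\Psi$. The vertical lines give a flow with return map $h$, so the result is $M$, with its curves $\mu_i$ and $\lambda_i$. The foliation descends and has the stated boundary holonomy. Lifting the paths $p$ joins every point, within its leaf, to $\mu_k$.
\end{proof}

\subsection{Pseudo-Anosov flows}\label{flows}
In the setting of Theorem~\ref{Order}, let $S$ be the interior of $F$ with the singular points removed. It has a flat structure in which stable leaves are horizontal and unstable leaves are vertical, and no stable leaf joins two punctures. The manifold $M^\circ$ is the mapping torus of $S$ with its ends compactified by tori. The class $\delta_i$ is the sum of the closed orbits along which the stable prongs meet $T_i$, oriented by the flow. For $\alpha\in H_1(T_i)$ we have $w(\alpha)\equiv\alpha\cdot\delta_i\pmod2$. The positive classes are the integral points of an open cone containing the class $\phi$ of the fiber \cite{Fr1}.

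If all $n_i\ge2$, then after a time change, collapsing the curves of slope $\alpha_i$ gives a pseudo-Anosov flow $\Phi$ on $Y$. The $i$-th core is an orbit with $n_i$ prongs \cite{Fr2}. The lifted flow on $\widetilde Y$ is a trivial line bundle over its orbit space $\Orb$, which is a plane \cite{FM}. In particular $Y$ is irreducible. The stable and unstable foliations descend to $\Orb$. Each leaf is a properly embedded line, or a star with one singular point, and a stable leaf meets an unstable leaf at most once. The group $\pi_1(Y)$ acts faithfully on the ideal circle of $\Orb$, preserving its orientation \cite{Fe}.

\subsection{Two results on groups}

\begin{theorem}[\cite{Th}; \cite{BIP,Ts}]\label{perfect}
Every compactly supported $C^\infty$ diffeomorphism of an open interval is a product of two commutators of such diffeomorphisms.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1]{BRW}}]\label{BRW}
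The fundamental group of a closed orientable irreducible 3-manifold is left-orderable if it has a nontrivial left-orderable quotient.
\end{theorem}

The second theorem applies whenever the group acts nontrivially by order-preserving bijections on a linearly ordered set.

\section{Main Theorem}

Theorem~\ref{Main} follows from this more precise statement.

\begin{theorem}\label{detailed}
There is $\epsilon>0$ such that each $s\in\R^k$ with $\max|s_i|<\epsilon$ is realized linearly by a transversely oriented $C^\infty$ taut foliation of $M$ transverse to a suspension flow.
\end{theorem}

We first assemble the proof from the lemmas that follow it.

\begin{proof}
For $s=0$ use the fibration. Otherwise, by renumbering the boundary components and possibly reversing the orientation of $F$, we reduce to finitely many cases, in each of which $s_k>0$.

Lemma~\ref{rep} gives a representation $\rho$ with the required holonomy on $T_1,\dots,T_{k-1}$, whose holonomy $f$ on $T_k$ has translation number $s_k$. Let $c$ be given by Lemma~\ref{correct}, and replace $\rho(b_1)$ by $c\,\rho(b_1)$. By \eqref{relation}, this multiplies $\rho(\lambda_k)$ on the left by $[c,\rho(b_1a_1b_1^{-1})]$, which equals $[c,\tau_\eta]$. The hypotheses of Lemma~\ref{glue} still hold. In the resulting foliation, the holonomy along every $\lambda_i$ is conjugate in $\D_\Z$ to $\tau_{s_i}$. Hence the foliation realizes $s$ linearly.
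\end{proof}

Let $V$ be the space of homomorphisms $\omega:\Pi\to\R$ that vanish on all $\lambda_i$. Put
$$\langle\omega,\omega'\rangle=\sum_j\bigl(\omega(a_j)\omega'(b_j)-\omega(b_j)\omega'(a_j)\bigr).$$
Up to sign this is the cup product on the capped-off surface, so it is invariant under $\omega\mapsto\omega\circ h$.

Suppose that representations $\rho$ depend smoothly on a parameter $\eta$, that $\rho(\lambda_i)=\id$ for $i<k$, and that
$$\rho(\gamma)(t)=t+\eta\,\omega_t(\gamma)+O(\eta^2)$$
for all generators, where $\omega_t$ is a path in $V$. Then the same expansion holds for every $\gamma\in\Pi$. Expanding the commutators in \eqref{relation} gives
\begin{equation}\label{area}
\rho(\lambda_k)(t)=t+\eta^2\langle\omega_t,\dot\omega_t\rangle+O(\eta^3),
\end{equation}
uniformly on compact intervals.

\begin{lemma}\label{path}
Two smooth paths in $V$ with $\langle\omega_t,\dot\omega_t\rangle>0$, defined on disjoint closed intervals, can be joined across the intervening gap by a smooth path with the same property.
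\end{lemma}

\begin{proof}
Define $z\in\mathbb C^g$ by $z_j=\omega(a_j)+i\omega(b_j)$. Then $\langle\omega,\dot\omega\rangle=\operatorname{Im}(\bar z\cdot\dot z)$, so $z\neq0$ on the given paths. Since $g\ge1$, we can join them smoothly with $z\ne0$. The required inequality then holds near the ends of the gap.

Replace $z$ by $e^{i\theta(t)}z$, where $\theta$ is nondecreasing, is constant near the ends of the gap, and runs from $0$ to a multiple of $2\pi$. This adds $\dot\theta|z|^2$ to $\langle\omega,\dot\omega\rangle$. Choose $\dot\theta$ large on the compact set where the inequality failed.
\end{proof}

Put $W=[0.4,0.6]$.

\begin{lemma}\label{rep}
There are $\epsilon>0$ and an integer $N\ge100$, with $\eta=1/N$ satisfying $\eta^2<\epsilon_0/2$, for which the following holds. If $\max|s_i|<\epsilon$ and $s_k>0$, there is a representation $\rho$ such that:
\begin{enumerate}
\item each generator moves points by less than $\epsilon_0/2$ and satisfies \eqref{match};
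\item $\rho(\lambda_i)=\tau_{s_i}$ for $i<k$;
\item $\rho(\lambda_k)$ agrees on $[0,1]$ with an element $f\in\D_\Z$ of translation number $s_k$;
\item on $W$ we have $f=\tau_{\eta^2}$ and $\rho(b_1a_1b_1^{-1})=\tau_\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\Sigma=s_1+\dots+s_{k-1}$, and let $\sigma\ge0$ be an extra parameter. Both $\Sigma$ and $\sigma$ will be much smaller than $\eta$. We define three model representations $\rho_0,\rho_{1/2},\rho_1$. The first two send $\lambda_i$ to $\tau_{s_i}$ for $i<k$, and send all other generators except $a_1,b_1$ to the identity.

Fix a smooth function $\kappa$ with $\kappa=0$ on $[-0.01,0.01]$ and $\kappa'>0$ elsewhere. Put
$$\rho_0(a_1)=\tau_\eta,\qquad \rho_0(b_1)(t)=\Bigl(1+\frac{\sigma+\Sigma}{\eta}\Bigr)\bigl(t+\eta\kappa(t)\bigr).$$
Since $\kappa$ is nondecreasing, $\rho_0(b_1a_1b_1^{-1})\ge\tau_{\eta+\sigma+\Sigma}$. Therefore
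\begin{equation}\label{neck}
\rho_0(\lambda_k)\ge\tau_\sigma,
\end{equation}
with equality at $t=0$ when the parameters are small.

With $A=\eta-\eta^2-\Sigma$, put
$$\rho_{1/2}(a_1)=\tau_A,\qquad\rho_{1/2}(b_1)(t)=\tfrac12+\tfrac{\eta}{A}\bigl(t-\tfrac12\bigr).$$
Then $\rho_{1/2}(b_1a_1b_1^{-1})=\tau_\eta$ and $\rho_{1/2}(\lambda_k)=\tau_{\eta^2}$.

Finally put $\rho_1(\gamma)=\tau_1\rho_0(h\gamma)\tau_{-1}$. As $h$ fixes every $\lambda_i$, we have $\rho_1(\lambda_i)=\tau_{s_i}$ for $i<k$, and $\rho_1(\lambda_k)=\tau_1\rho_0(\lambda_k)\tau_{-1}$.

When $\sigma=s_1=\dots=s_{k-1}=0$, each model $\rho_m$ is smooth in $\eta$ and has a first-order term $\omega^m_t\in V$. The values of $\omega^0_t$ and $\omega^{1/2}_t$ on $(a_1,b_1)$ are $(1,\kappa(t))$ and $(1,t-\frac12)$, and $\omega^1_t=\omega^0_{t-1}\circ h$. So $\langle\omega^m_t,\dot\omega^m_t\rangle$ equals $\kappa'(t)$, $1$ and $\kappa'(t-1)$ respectively. By Lemma~\ref{path} there is a smooth path $\omega_t$ with $\langle\omega_t,\dot\omega_t\rangle>0$ on $[0.05,0.95]$ and
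$$\omega_t=\begin{cases}\omega^0_t,&t\le0.25,\\ \omega^{1/2}_t,&0.35\le t\le0.65,\\ \omega^1_t,&t\ge0.75.\end{cases}$$

Choose compactly supported smooth functions $\chi_0,\chi_{1/2},\chi_1,\chi_*\ge0$ with sum $1$ on $[-1,2]$. We require that each $\chi_m$ be supported in the interval assigned to $\omega^m$ above, and that $\chi_0,\chi_{1/2},\chi_1$ equal $1$ on $[-1,0.2]$, $[0.38,0.62]$, $[0.8,2]$ respectively. Put $\rho(\lambda_i)=\tau_{s_i}$ for $i<k$. For the other generators put
$$\rho(\gamma)(t)=t+\sum_m\chi_m(t)\bigl(\rho_m(\gamma)(t)-t\bigr)+\chi_*(t)\,\eta\,\omega_t(\gamma).$$

First take $\sigma=s_1=\dots=s_{k-1}=0$. Then $\rho(\gamma)$ tends to $\id$ in $C^\infty$ as $\eta\to0$, and its first-order term on $[-1,2]$ is $\omega_t(\gamma)$. Using \eqref{area}, fix $\eta=1/N$ so small that:
\begin{itemize}
\item the generators act by diffeomorphisms moving points by less than $\epsilon_0/2$;
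\item all subwords of $\lambda_k$ and of the words $h\gamma$, for generators $\gamma$, move points by less than $0.01$;
\item $\rho(\lambda_k)>\id$ on $[0.05,0.95]$.
\end{itemize}
These conditions are open. They persist for $0\le\sigma\le\epsilon_1$ and $|s_i|\le\epsilon_1$ $(i<k)$, for some $\epsilon_1>0$.

Because of the small displacements, these words agree with the model $\rho_0$ on $[-0.1,0.1]$, with $\rho_{1/2}$ on $W$, and with $\rho_1$ on $[0.9,1.1]$. This gives (1), (2) and (4). It also shows that $\rho(\lambda_k)$ agrees on $[0,1]$ with some $f_\sigma\in\D_\Z$, depending continuously on the parameters.

By \eqref{neck}, $f_0(0)=0$ and $f_{\epsilon_1}>\id$ everywhere. By compactness there is $\epsilon\in(0,\epsilon_1)$ with $f_{\epsilon_1}\ge\tau_\epsilon$ for all permitted $s_1,\dots,s_{k-1}$. Translation number is continuous, so for $0<s_k<\epsilon$ some $f_\sigma$ has translation number $s_k$.
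\end{proof}

\begin{lemma}\label{correct}
Let $\eta=1/N$ with $N\ge100$. Suppose $f\in\D_\Z$ has translation number $s>0$ and equals $\tau_{\eta^2}$ on $W$. Then there is $c\in\D$, supported in $[0.45,0.55]$ and moving points by less than $\eta^2$, with the following property. The element $f'\in\D_\Z$ that agrees on $[0,1]$ with $[c,\tau_\eta]f$ is conjugate in $\D_\Z$ to $\tau_s$.
\end{lemma}

\begin{proof}
Since $f>\id$, there is a unique $\psi\in\D$ with $\psi f=\tau_1\psi$ and $\psi(t)=N^2t$ on $W$. The map $R=\psi\tau_1\psi^{-1}$ lies in $\D_\Z$ and has translation number $1/s$. Hence $R$ moves some point by exactly $1/s$, and $E=R\tau_{-1/s}$ has a fixed point.

Write $E=E'E''$ in $\D_\Z$, where $E'$ agrees with $E$ near the integer translates of this fixed point and is supported close to them. Each factor is the periodic extension of a diffeomorphism compactly supported in an open interval of length $1$. By Theorem~\ref{perfect},
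$$E=[D_4,C_4]\cdots[D_1,C_1],$$
where $C_j$ and $D_j$ are periodic extensions of diffeomorphisms compactly supported in an open unit interval $I_j$.

Work on $W$ in the coordinate $y=N^2t$. In it, $f$ is $\tau_1$ and $\tau_\eta$ is $\tau_N$. Translate the $I_j$ by integers so that the sixteen intervals
$$I_j,\quad I_j+2,\quad I_j+N,\quad I_j+N+2\qquad(j=1,\dots,4)$$
occur in this order, with gaps of length at least $1$, inside $[0.45N^2,0.55N^2]$. There is room because $4(N+6)<N^2/10$.

Let $c$ equal $C_j^{-1}$ on $I_j$, equal $D_j^{-1}$ on $I_j+2$, and be the identity elsewhere. Then $[c,\tau_N]$ equals $C_j^{-1},D_j^{-1},C_j,D_j$ on the four intervals with index $j$, and is the identity off the sixteen intervals. An orbit of $f'=[c,\tau_N]\tau_1$ that crosses $W$ is acted on once by each of these maps, in order. So if $y$ is to the left of all the intervals and $f'^n(y)$ is to their right, both within $W$, then
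$$f'^n(y)=E(y)+n.$$

We have $f'>\id$. Let $\psi'\in\D$ satisfy $\psi'f'=\tau_1\psi'$ and agree with $\psi$ near the left end of $W$. The displayed formula gives $\psi'=E^{-1}\psi$ near the right end of $W$. This identity persists through $t=1.44$, because $f'=f$ in between. For $t\in[0.4,0.44]$ it follows that
$$\psi'(t+1)=E^{-1}R\,\psi(t)=\psi'(t)+1/s.$$
This interval contains a fundamental domain for $f'$, and $f'$ commutes with $\tau_1$. Hence the identity $\psi'(t+1)=\psi'(t)+1/s$ holds for all $t$. So $s\psi'$ lies in $\D_\Z$, and it conjugates $f'$ to $\tau_s$.
\end{proof}

\section{Left orders and $\R$-covered foliations}

We now prove Theorem~\ref{Order}. A positive class has $u(\delta_i)>0$, so we may assume the hypothesis of (a) throughout. Put $G=\pi_1(M^\circ)$ and $\Gamma=\pi_1(Y)$.

\begin{proof}[Proof of Theorem~\ref{Order}]
Lemma~\ref{tree} shows that the stable leaves of $\Orb$ form a tree. Lemma~\ref{local} puts a linear order at each of its points. Lemma~\ref{global} assembles these into a linearly ordered set on which $\Gamma$ acts nontrivially, and (a) follows from Theorem~\ref{BRW}. Lemma~\ref{cover} turns this action into the foliation required in (b).
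\end{proof}

Let $\Orb^\circ$ be the complement of the singular points of $\Orb$. Since all $n_i\ge3$, the singular points are exactly the lifts of the cores. The orbit space of the universal cover of the interior of $M^\circ$ is $\widetilde S$. Thus $\widetilde S\to\Orb^\circ$ is a covering, with deck group $G_0=\ker(G\to\Gamma)$.

From now on, \emph{leaf} means stable leaf, and a \emph{transversal} is a compact unstable segment in $\Orb^\circ$. The leaves met by a transversal form a \emph{straight segment}. A \emph{direction} at a leaf $x$ is a component of $\Orb\setminus x$. Let $[x,y]$ consist of $x$, $y$ and the leaves that separate them.

\begin{lemma}\label{tree}
\begin{enumerate}
\item If the interiors of two distinct transversals meet the same leaves, then they are opposite sides of a foliated rectangle with no singular point in its interior. In particular their endpoints lie on the same leaves.
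\item For $x\ne y$, the set $[x,y]$ is a finite concatenation of straight segments. For any leaves $x,y,z$, the sets $[x,y]$, $[y,z]$, $[x,z]$ have a common element.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The transversals are disjoint, since a leaf meets an unstable leaf at most once. Together with any two regular leaves that cross them, they bound a disk with four convex corners. All singular points have at least three prongs, so by the index formula this disk contains none.

The union of these disks is a foliated rectangle missing its top and bottom. It lifts to a Euclidean rectangle in $\widetilde S$. In the metric completion, each missing side is a horizontal segment containing at most one puncture. It therefore projects into a single leaf.

(2) Any two leaves are joined by a finite chain of straight segments. Suppose two consecutive segments leave their common endpoint in the same direction. Then they share an initial subsegment, and by (1) the maximal shared subsegment is closed. Delete it from both. Either the chain loses a segment, or the two segments now leave their junction in different directions.

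After finitely many steps, the latter holds at every junction. Each interior leaf of the chain then separates the earlier leaves from the later ones. Conversely, a leaf separating the two ends must occur in the chain. So the chain is $[x,y]$. Applying the same procedure to $[y,x]$ followed by $[x,z]$ deletes their common part, which ends at a leaf lying in all three sets.
\end{proof}

Choose an upward direction on $\widetilde S$. A \emph{label} at $z\in\widetilde S$ is a pair $(z,j)$ with $j\in\Z$. It \emph{points} up if $j$ is even and down if $j$ is odd. Let $G$ act by
$$\gamma(z,j)=(\gamma z,\,j+u(\gamma)).$$
Because $u$ reduces to $w$, this action respects the side to which a label points. Dividing by $G_0$, we obtain labels at the points of $\Orb^\circ$, with an action of $\Gamma$. The labels at a point are ordered like $\Z$, consecutive labels point to opposite sides of the leaf, and labels can be transported along paths.

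For a direction $e$ at a leaf $x$, let $L(x,e)$ be the set of labels at a nonsingular point of $\partial e$ that point into $e$. We identify different such points by transport in a thin collar of $\partial e$ in $e$. Let $L(x)$ be the disjoint union of the sets $L(x,e)$.

\begin{lemma}\label{local}
The sets $L(x)$ can be linearly ordered, $\Gamma$-invariantly, so that the labels at each nonsingular point of $x$ occur in their natural order and are unbounded above and below in $L(x)$.
\end{lemma}

\begin{proof}
For a regular leaf use the natural order. For the singular leaves, it suffices to order one $L(x)$ from each $\Gamma$-orbit, invariantly under the stabilizer of $x$.

Let $x$ correspond to the torus $T_i$, and drop the index $i$. Choose a puncture of $\widetilde S$ over the singular point of $x$. Number the sectors between its stable prongs consecutively by $e\in\Z$, with the even sectors lying above the puncture. An element $\gamma\in\pi_1(T)$ shifts the sectors by $\nu(\gamma)=\pm\gamma\cdot\delta$. We choose the numbering so that $\nu(\alpha)=n$. Then
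$$L(x)=\{(e,j)\in\Z^2:e\equiv j\bmod2\}\big/\Z\,(n,u(\alpha)).$$
The stabilizer of $x$ is $\pi_1(T)/\langle\alpha\rangle\cong\Z$, and $\gamma$ acts by adding $(\nu(\gamma),u(\gamma))$. The natural orders on the prongs require that
$$(e,j)<(e\pm1,j+1).$$

Define the \emph{height} of $(e,j)$ to be $j-e\,u(\alpha)/n$. It is well defined on $L(x)$. Since $|u(\alpha)|<n$, height strictly increases in each required inequality. The heights of the labels on a prong are unbounded in both directions. The stabilizer translates heights by the homomorphism
$$\gamma\mapsto u(\gamma)-\nu(\gamma)u(\alpha)/n.$$

Suppose $u(\delta)\ne0$. This homomorphism is nonzero on $\delta$, so it is injective on the stabilizer. Distinct elements of one orbit therefore have distinct heights. Order $L(x)$ by height, and break ties using a fixed order on the set of orbits. This order is invariant.

Suppose instead that $a=\frac12(n+u(\alpha))$ is prime to $n$. If $(e,j)$ has height $0$, then $n(e+j)/2=ea$. So $n$ divides $e$, and $(e,j)$ is a multiple of $(n,u(\alpha))$. Height is additive, so it is injective on $L(x)$, and we order by height.
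\end{proof}

For a regular leaf $x$, enlarge $L(x)$ to an ordered set $\widehat L(x)$ by inserting a \emph{cut} between each two consecutive labels. For singular $x$ put $\widehat L(x)=L(x)$. Let $\Omega$ be the set of all cuts on all regular leaves. The group $\Gamma$ acts on $\Omega$ nontrivially, because it moves some regular leaf.

\begin{lemma}\label{global}
There is a $\Gamma$-invariant linear order on $\Omega$ that extends the order of the cuts on each leaf.
\end{lemma}

\begin{proof}
Consider a transversal running from a leaf $x_1$ to a leaf $x_2$. Number the labels along it by consecutive integers. They point alternately forward and backward. Let $\xi\in\widehat L(x_1)$ be any element other than a forward label. By Lemma~\ref{local}, $\xi$ lies between two consecutive forward labels $j-1$ and $j+1$. Define its \emph{image} in $L(x_2)$ to be the backward label $j$.

By Lemma~\ref{tree}(1), the image does not depend on the choice of transversal. It is also unchanged if we subdivide the transversal and take successive images, since $j$ lies between $j-1$ and $j+1$ at the point of subdivision.

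Now let $\xi$ be a cut on a leaf $y$. Put $\xi_y=\xi$. For $x\ne y$, define $\xi_x\in L(x)$ by taking successive images along $[y,x]$. This is possible because at each junction the current element points back toward $y$, and hence not along the next segment. Any two subdivisions of $[y,x]$ have a common refinement, so $\xi_x$ is well defined.

Let $\xi,\xi'$ be distinct cuts on leaves $y,y'$. For $x\in[y,y']$, the elements $\xi_x$ and $\xi'_x$ are distinct. We claim that their order in $\widehat L(x)$ is independent of $x$. It suffices to compare the ends $x_1,x_2$ of a straight subsegment, with $x_1$ nearer to $y$. There $\xi_{x_2}$ is a backward label $j$, and $\xi'_{x_1}$ is a forward label $j'$. By construction,
$$j-1<\xi_{x_1}<j+1\ \text{ in }\widehat L(x_1),\qquad j'-1<\xi'_{x_2}<j'+1\ \text{ in }\widehat L(x_2).$$
Since $j$ and $j'$ have opposite parity, at either end $\xi$ precedes $\xi'$ exactly when $j<j'$. This proves the claim.

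Declare $\xi<\xi'$ if $\xi_x<\xi'_x$ for $x\in[y,y']$. Given three cuts, Lemma~\ref{tree}(2) provides one leaf $x$ at which all three comparisons can be made. As $\widehat L(x)$ is linearly ordered, the relation is transitive. Every step of the construction is $\Gamma$-equivariant.
\end{proof}

\begin{lemma}\label{cover}
If $u$ is positive, then $Y$ has a transversely oriented $\R$-covered taut foliation topologically transverse to $\Phi$.
\end{lemma}

\begin{proof}
For a regular leaf $\ell$ of $\widetilde S$, let $\xi(\ell,j)\in\Omega$ be the cut between its labels $j$ and $j+1$. Then $\gamma\,\xi(\ell,j)=\xi(\gamma\ell,j+u(\gamma))$ for $\gamma\in G$. Call two regular leaves \emph{adjacent} if they cross a common vertical segment. For adjacent leaves, the definition of the order gives
\begin{equation}\label{adjacent}
\xi(\ell,j)<\xi(\ell',j+1).
\end{equation}

Fix a regular leaf $\ell_0$, and let $\Omega_0$ be the union of the $\Gamma$-orbits of the cuts $\xi(\ell_0,j)$. The lexicographic product $\Omega_0\times\mathbb Q$ is a countable dense order without endpoints. Completing it gives an action of $\Gamma$ on $\R$ by increasing homeomorphisms, with $\Omega_0$ embedded equivariantly. The points $y_j=\xi(\ell_0,j)$ tend to $\pm\infty$ as $j\to\pm\infty$.

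\emph{Claim.} Let $Q\subset\widetilde Y$ be open with compact closure, and let $y\in\R$. As $t\to\pm\infty$, we have $\gamma y\to\pm\infty$, uniformly over those $\gamma\in\Gamma$ for which $\Phi_tQ$ meets $\gamma Q$.

Choose a compact set $\widehat Q$ in the universal cover of $M^\circ$ whose image contains $Q$. Each regular leaf that lies under a point of $\widehat Q$ crosses one of finitely many vertical segments; near the boundary, use segments crossing the stable prongs. So all these leaves are joined to $\ell_0$ by chains of at most $C$ adjacencies, for some $C$.

If $\Phi_tQ$ meets $\gamma Q$, then an orbit segment of duration $t$ over a regular leaf runs from $Q$ to $\gamma Q$. It lifts to a segment from $\widehat Q$ to $\hat\gamma\widehat Q$, for some lift $\hat\gamma\in G$ of $\gamma$. Thus $\hat\gamma\ell_0$ is joined to $\ell_0$ by at most $2C$ adjacencies, and \eqref{adjacent} gives
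$$y_{j+u(\hat\gamma)-2C}\le\gamma y_j\le y_{j+u(\hat\gamma)+2C}.$$
Since $u$ is positive and $M^\circ$ is compact, $u(\hat\gamma)\to\pm\infty$ uniformly. This proves the claim.

Choose a compactly supported continuous function $\chi\ge0$ on $\widetilde Y$ whose $\Gamma$-translates sum to $1$. Put
$$A(z,y)=\sum_{\gamma\in\Gamma}\chi(\gamma z)\,\gamma y .$$
This function is continuous and invariant under the diagonal action of $\Gamma$. It is an increasing homeomorphism in $y$. By the claim, $A(\Phi_tz,y)\to\mp\infty$ as $t\to\pm\infty$, locally uniformly in $(z,y)$.

Let $\beta(a)=\max(0,\min(a,1))$, and put
$$B(z,y)=\int_0^\infty\beta\bigl(A(\Phi_tz,y)\bigr)\,dt-\int_{-\infty}^0\Bigl(1-\beta\bigl(A(\Phi_tz,y)\bigr)\Bigr)\,dt .$$
Then $B$ is finite, continuous and invariant, and $B(\Phi_tz,y)=B(z,y)-t$. It is strictly increasing in $y$, because $A(\Phi_tz,y)=\frac12$ for some $t$. By monotone convergence it tends to $\pm\infty$ as $y\to\pm\infty$.

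The equation $B(z,D(z))=0$ therefore defines a continuous equivariant map $D:\widetilde Y\to\R$, which is an increasing homeomorphism on every flow line. Together with the projection to $\Orb$, it identifies $\widetilde Y$ with $\Orb\times\R$. The level sets of $D$ descend to a transversely oriented $\R$-covered foliation of $Y$. Every leaf meets every orbit of $\Phi$, including the cores, so the foliation is taut.
\end{proof}

\section{Examples}\label{Examples}

Let $K$ be a hyperbolic fibered knot of genus $g$ in an integer homology sphere, with degeneracy locus $\delta=P\mu+d\lambda$. The manifold $M^\circ$ is the exterior of $K$ and the singular orbits. So $H_1(M^\circ)$ is freely generated by $\mu$ and the meridians $\alpha_i$ of the singular orbits. Here $n_i\geq3$ is the number of prongs of the corresponding orbit.

Orient the $\alpha_i$ so that $\lambda$ is homologous to the sum of the meridians of the singular points in a fiber. For $m\in\Z$, define $u_m$ by
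$$u_m(\mu)=d-2m,\qquad u_m(\alpha_i)=n_i-2 .$$
This class reduces to $w$. It satisfies the hypotheses of Theorem~\ref{Order}(a) at each singular orbit, since $n_i-1$ is prime to $n_i$. The Euler--Poincar\'e formula gives $u_m(\lambda)=4g-2-P$.

Let $\alpha=p\mu+q\lambda$ with $q>0$, and put $r=p/q$ and $n=Pq-dp$. In all cases below $n>0$. We compute
$$u_m(\alpha)=2\bigl((2g-1)q-mp\bigr)-n,\qquad u_m(\delta)=2\bigl((2g-1)d-mP\bigr).$$
So $|u_m(\alpha)|<n$ is equivalent to
\begin{equation}\label{range}
0<(2g-1)q-mp<n .
\end{equation}

\begin{proof}[Proof of Corollary~\ref{Near}]
(a) For $r=0$ use the fibration. We have $u_m=u_0-2m\phi$, so there is $m_0$ such that $u_m$ or $-u_m$ is positive whenever $|m|>m_0$. For $r\ne0$, the solutions of \eqref{range} are the integers in an open interval of length $n/|p|=(P-dr)/|r|$. If $|r|$ is small, this interval contains some $m$ with $|m|>m_0$, and $n\ge3$. Apply Theorem~\ref{Order}(b) to $\pm u_m$.

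(b) Let the slopes on $L$ be $\alpha_j=p_j\mu_j+q_j\lambda_j$. If some $p_j=0$, the filled manifold has positive first Betti number. It is irreducible or $S^2\times S^1$ by Corollary~\ref{Maincor}, so its group is left-orderable by Theorem~\ref{BRW}. Assume now that all $p_j\ne0$.

Define $u$ on the meridians of the singular orbits as above. Since the linking numbers vanish, each $u(\lambda_j)$ is then determined. Each $u(\mu_j)$ can be chosen independently, subject only to its parity. As it varies, $u(\alpha_j)$ runs through an arithmetic progression with difference $2|p_j|$. Near the multislope of the fiber we have $n_j>2|p_j|$. Then $n_j\ge3$, and at least two choices give $|u(\alpha_j)|<n_j$. At most one of them has $u(\delta_j)=0$. Apply Theorem~\ref{Order}(a).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Sphere}]
The case $p=0$ follows from Theorem~\ref{BRW}, so assume $p\neq0$. In cases (a) and (b) we have $|p|<n$. If $n\le2$, then $|p|=1$ and $n=2$. The filling is then an integer homology sphere with a pseudo-Anosov flow. Its action on the ideal circle lifts to $\R$ because the Euler class vanishes, and Theorem~\ref{BRW} applies. In case (c) we have $n>(P-2g+1)q\ge2$. So we may assume $n\ge3$ in all cases. It remains to solve \eqref{range} with $u_m(\delta)\ne0$.

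(a) We need $m\ne0$ with $2g-1-P<mr<2g-1$. If $P\le2g-1$, this interval omits $0$ and has length $P>|r|$, so a solution exists. Otherwise take $mr=|r|$.

(b) A solution of \eqref{range} exists because $|p|<n$. If it had $u_m(\delta)=0$, then $(2g-1)q-mp$ would equal $mn$, contradicting \eqref{range}.

(c) Take $m=1$. Then \eqref{range} says that $r<2g-1<P$, and $u_1(\delta)=2(2g-1-P)\ne0$.
\end{proof}

\begin{example}
According to \cite{Zh}, the census manifold $o9_{19364}$ is the exterior of an L-space knot in $S^3$ with genus $14$ and degeneracy slope $48$. Its non-L-space slopes are those less than $27$. Zhao obtains left-orderability for slopes up to $24$ and leaves the interval $(24,27)$ open. Here $d=1$ and $P=48>2g$. By Corollary~\ref{Sphere}(c), every non-L-space surgery on this knot has left-orderable fundamental group.
\end{example}

\end{document}
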